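\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\QQ}{\mathbf{Q}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\theenumi}{\roman{enumi}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\loc}{loc}

\title[The sharp bound for the torsion function]{The sharp constant in the spectral bound for the torsion function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 35J25, 49Q10, 35B27, 60J65}
\keywords{torsion function, Dirichlet eigenvalue, sharp constant, exit time, generalized maximizer, homogenization}

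\begin{document}

\begin{abstract}
We determine, in every dimension $d\geq2$, the supremum over all open sets of the product of the bottom of the Dirichlet spectrum and the maximum of the torsion function. It is given in terms of Bessel functions and one first-order differential equation, and it equals $d/8+\sqrt{\pi d}/4+O(d^{1/3})$ for large $d$. The same constant is valid for Schr\"odinger operators with nonnegative potentials. No set of finite measure is optimal. Instead, every maximizing sequence converges, after translation and scaling, to a unique radial ``generalized maximizer''.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the shape optimization problem
\begin{equation}\label{eq:problem}
 C_d:=\sup\big\{\GG(\Om)\colon \emptyset\neq\Om\subset\Rd \text{ open},\ \lambda(\Om)>0\big\},
 \qquad \GG(\Om):=\lambda(\Om)\,\|w_\Om\|_\infty,
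\end{equation}
in dimension $d\geq2$. Here $\lambda(\Om)$ is the bottom of the spectrum of the Dirichlet Laplacian, and $w_\Om$ is the torsion function, which solves $-\Delta w=1$ in $\Om$ with zero boundary values. The functional $\GG$ is invariant under translations and dilations.

It costs nothing to include a potential $0\leq V\in L^\infty_{\loc}(\Om)$. We set
\[
 \lambda(\Om,V):=\inf\left\{\int_\Om \big(|\nabla f|^2+Vf^2\big)\,dx\colon f\in C_c^\infty(\Om),\ \|f\|_2=1\right\}.
\]
If $\Om$ is bounded and smooth and $V$ is bounded, $w_{\Om,V}\in H_0^1(\Om)$ denotes the solution of $-\Delta w+Vw=1$, extended by zero to $\Rd$. In general, $w_{\Om,V}$ is the increasing limit of these solutions along an exhaustion of $\Om$ by smooth, relatively compact open subsets. We drop $V$ from the notation when $V=0$.

\medskip

The finiteness of $C_d$ is a basic fact of spectral geometry: the torsion function is bounded whenever the spectrum stays away from zero. Ba\~nuelos and Carroll \cite{BaCa} bounded $\GG$ on simply connected planar domains. For arbitrary open sets, van den Berg and Carroll \cite{BeCa} proved that $1\leq\GG(\Om)\leq4+3d\log2$ (see also \cite{GiSm}). The lower constant $1$ is sharp, by results of van den Berg \cite{Be} and of Henrot, Lucardesi and Philippin \cite{HLP}. For the upper constant, Vogt \cite{Vo} obtained
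\begin{equation}\label{eq:vogt}
 C_d\leq\frac d8+0.61\sqrt d+1,
\end{equation}
while balls give $C_d\geq d/8+O(d^{1/3})$. Ba\~nuelos, Mariano and Wang \cite{BMW} refined Vogt's method and extended it to higher moments of the Brownian exit time. In the plane these upper bounds exceed $2$, whereas the equilateral triangle gives $4\pi^2/27\approx1.46$. To our knowledge, $C_d$ has not been determined in any dimension $d\geq2$. The existence of optimal sets, discussed in \cite{HLP,BMW}, has likewise remained open.

\medskip

Our first result identifies $C_d$. Let $j_1<j_2<\dots$ be the positive zeros of the Bessel function $J_{d/2-1}$. We consider the differential equation
\begin{equation}\label{eq:beta}
 \beta'=\frac{1-\beta^2}{1+3\beta^2}\left(3\beta^2-1-\frac{d-1}{r}\,\beta\right)\quad\text{for } r>0,
 \qquad \lim_{r\to\infty}\beta(r)=\frac1{\sqrt3},
\end{equation}
together with the matching condition
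\begin{equation}\label{eq:R}
 \frac{J_{d/2}(R)}{J_{d/2-1}(R)}=\beta(R)+\frac{2R}{d}\big(1-\beta(R)^2\big),\qquad 0<R<j_1 .
\end{equation}

\begin{theorem}\label{thm:sharp}
Let $d\geq2$. Each of \eqref{eq:beta} and \eqref{eq:R} has exactly one solution, and
\begin{equation}\label{eq:M}
 C_d=M_d:=\frac{R^2}{2d}+\frac{1}{2(1-\beta(R)^2)} .
\end{equation}
The supremum in \eqref{eq:problem} is the same over bounded, connected, smooth sets. Moreover, whenever $V\geq0$ and $\lambda(\Om,V)>0$,
\begin{equation}\label{eq:strict}
 \lambda(\Om,V)\,w_{\Om,V}(x)<M_d\qquad\text{for every }x\in\Om .
\end{equation}
\end{theorem}

A numerical integration of \eqref{eq:beta}, which plays no role in the proofs, gives $M_2\approx1.66$ and $M_3\approx1.92$.

The shape of nearly optimal sets is governed by the radial function
\begin{equation}\label{eq:W}
 W(y):=\begin{cases}
 M_d-\dfrac{|y|^2}{2d},& |y|\leq R,\\[2ex]
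 \dfrac1{2(1-\beta(|y|)^2)},& |y|\geq R.
 \end{cases}
\end{equation}
It is Lipschitz and decreases from $M_d$ at the origin to $3/4$ at infinity.

\begin{theorem}\label{thm:structure}
Let $\Om_k$ be open sets with $\lambda(\Om_k)=1$, and let $x_k\in\Om_k$ satisfy $w_{\Om_k}(x_k)\to M_d$. Then:
\begin{enumerate}
\item $w_{\Om_k}(x_k+\cdot)\to W$ in $L^2_{\loc}(\Rd)$;
\item $|B_L(x_k)\setminus\Om_k|\to0$ for every $L>0$;
\item every open ball which meets $\{|y|\geq R\}$ also meets $\partial\Om_k-x_k$ for all large $k$.
\end{enumerate}
In particular, no open set of finite measure attains the supremum in \eqref{eq:problem}.
\end{theorem}

Thus a nearly optimal set fills almost all of a large ball, while its boundary becomes dense outside the core $B_R$. The restriction to finite measure in the last assertion is needed. A disjoint union of translates of a bounded maximizing sequence, normalized by $\lambda=1$, has $\GG=M_d$, although by \eqref{eq:strict} its torsion function has no maximum point.

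To describe the limit object we enlarge the class of competitors. As in the work of Dal Maso and Garroni \cite{DMG} on relaxed Dirichlet problems, we take the torsion function itself as the unknown, subject to $\Delta w\geq-1$.

\begin{definition}\label{def:gen}
A bounded Borel function $w\colon\Rd\to[0,\infty)$ is \emph{admissible} if
\begin{enumerate}
\item for all $x\in\Rd$ and $r>0$, the mean of $w$ over $\partial B_r(x)$ is at least $w(x)-r^2/(2d)$;
\item for all $f\in H^1(\Rd)$,
\[
 \QQ_w(f):=\int_{\Rd}\big(w^2|\nabla f|^2+(w-w^2)f^2\big)\,dx\geq0 .
\]
\end{enumerate}
A \emph{generalized maximizer} is an admissible function which takes the value $C_d$ at some point.
\end{definition}

We will see that $w_{\Om,V}$ is admissible when $\lambda(\Om,V)\geq1$.

\begin{corollary}\label{cor:gen}
Every admissible function is bounded by $C_d$. The function $W$ is a generalized maximizer, and every generalized maximizer agrees almost everywhere with a translate of $W$.
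\end{corollary}

The function $W$ solves $-\Delta W+\mu W=1$ for the measure $\mu=(1+\Delta W)/W$. This measure vanishes in $B_R$, charges the sphere $\partial B_R$, and has a positive density outside which tends to $4/3$. The optimal configuration is therefore a ball enclosed by a permeable membrane and immersed in an absorbing medium. Open sets imitate it through fine perforation, by the mechanism of Cioranescu and Murat \cite{CiMu}.

The proofs start from the ground state substitution by the torsion function, familiar from the effective potential of Arnold, David, Jerison, Mayboroda and Filoche \cite{ADJMF}. It turns the condition $\lambda\geq1$ into $\QQ_w\geq0$, in which neither $\Om$ nor any derivative of $w$ appears. If $|\nabla f|<f$, the integrand of $\QQ_w(f)$ is strictly concave in $w$. We construct one radial test function $F$ for which $W$ maximizes $\QQ_w(F)$ among all admissible $w$ with $w(0)\geq M_d$, the maximum being zero. This gives the upper bound together with a stability estimate (Proposition~\ref{prop:stab}). The delicate point is to check that $\mu\geq0$, which is what makes the bound sharp. The only substantial result that we quote is the density theorem of Dal Maso and Mosco \cite{DMM}.

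Finally, we find the correct second term in \eqref{eq:vogt}. Its order $\sqrt d$ is sharp, even though balls do not reach it.

\begin{theorem}\label{thm:asym}
For every $d\geq2$ we have $C_d>d/8+\sqrt{\pi d}/4$. As $d\to\infty$,
\[
 C_d=\frac d8+\frac{\sqrt{\pi d}}4+O(d^{1/3}).
\]
\end{theorem}

\medskip

The torsion function comes from Saint-Venant's theory of twisted beams, but the constant $C_d$ has several other meanings. The mean exit time of standard Brownian motion started at $x\in\Om$ is $2w_\Om(x)$, so \eqref{eq:strict} is the best possible bound for this time in terms of $\lambda(\Om)$. Also, $\|w_\Om\|_\infty$ and $1/\lambda(\Om)$ are the norms of the Green operator on $L^\infty$ and on $L^2$, and $M_d$ is the largest possible ratio of the two. In the theory of localization, $w_{\Om,V}$ is the landscape function of Filoche and Mayboroda \cite{FiMa}, and Theorem~\ref{thm:sharp} gives the optimal lower bound for the ground state energy in terms of the height of the landscape. The corresponding problems for convex sets and for simply connected planar domains \cite{BaCa,BMW,HLP} are different, and we do not treat them.

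\section{The radial profile}\label{sec:profile}

This section is devoted to the construction of $W$ and of the test function that goes with it. We identify radial functions on $\Rd$ with functions of $r=|y|$.

\begin{lemma}\label{lem:beta}
Problem \eqref{eq:beta} has exactly one solution. It is nonincreasing and satisfies $1/\sqrt3\leq\beta<1$.
\end{lemma}

\begin{proof}
For $T>0$, solve the equation backwards from $\beta_T(T)=1/\sqrt3$. The constants $\pm1$ are solutions, so $|\beta_T|<1$ and $\beta_T$ exists on $(0,T]$. The function $\Gamma:=3\beta_T^2-1-(d-1)\beta_T/r$ is negative at $T$. Suppose that it has a largest zero $r_0<T$. Then $\beta_T'(r_0)=0$ and $\beta_T(r_0)>1/\sqrt3$, whence $\Gamma'(r_0)=(d-1)\beta_T(r_0)/r_0^2>0$. This contradicts $\Gamma<0$ on $(r_0,T]$. So $\Gamma<0$ throughout, and $\beta_T$ is decreasing.

For $T'>T$ we have $\beta_{T'}(T)>\beta_T(T)$, and hence $\beta_{T'}>\beta_T$ on $(0,T]$. As $T\to\infty$, the functions $\beta_T$ increase to a nonincreasing solution $\beta$ with
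\[
 1/\sqrt3\leq\beta\leq1,\qquad 3\beta^2-1\leq(d-1)/r .
\]
It tends to $1/\sqrt3$. In particular it is not the constant solution $1$, so $\beta<1$.

The derivative in $\beta$ of the right-hand side of \eqref{eq:beta} tends to $2/\sqrt3>0$ as $(r,\beta)\to(\infty,1/\sqrt3)$. The distance between two solutions of \eqref{eq:beta} is therefore nondecreasing for large $r$. Since it tends to zero, the solutions coincide.
\end{proof}

We now set
\[
 u:=\frac1{2(1-\beta^2)},\qquad \eps(r):=2-\frac{d-1}r .
\]
Then $u'\leq0$ and $u\to3/4$ at infinity. For $r\geq d/2$ we have $1/r\leq\eps<2$. All the sign conditions needed later come from the next lemma.

\begin{lemma}\label{lem:outer}
For $r\geq d/2$,
\begin{gather}
 \eps u^2\geq\frac\pi8,\qquad \eps>\frac{(1-\beta)^2(1+2\beta)}{\beta},\label{eq:key}\\
 u'>-\frac12,\qquad \Delta u>-1 .\label{eq:signs}
\end{gather}
Moreover, $\Delta u\to0$ as $r\to\infty$.
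\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} \ {\sl An integral formula.} \ Define
\[
 P:=\frac{\beta^2}{(1-\beta^2)(1+3\beta^2)},\qquad
 S:=\frac{\beta(1+3\beta)}{(1+\beta)(1+3\beta^2)} .
\]
Since $u'=\beta\beta'/(1-\beta^2)^2$, equation \eqref{eq:beta} reads
\begin{equation}\label{eq:u}
 u'=\eps P-S .
\end{equation}
We also have the identities
\begin{equation}\label{eq:PS}
 P=\frac u2-\frac1{4(1+3\beta^2)},\quad S=\frac12+(1-\beta)\kappa(\beta),\quad
 \kappa(\beta):=\frac{3\beta^2-1}{2(1+\beta)(1+3\beta^2)} .
\end{equation}
On $[1/\sqrt3,1]$ the function $\kappa$ increases from $0$ to $1/8$, because
\[
 \frac{\kappa'}{\kappa}=\frac{12\beta}{9\beta^4-1}-\frac1{1+\beta}>0 .
\]
Thus $u'=\eps u/2-g$, where $g:=S+\eps/(4+12\beta^2)$ satisfies
\begin{equation}\label{eq:g}
 \frac12\leq g\leq\frac12+\frac{1-\beta}8+\frac\eps8\qquad\text{for }r\geq d/2 .
\end{equation}
As $u$ is bounded at infinity, integration gives
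\begin{equation}\label{eq:int}
 u(r)=\int_0^\infty e^{-s}\Big(1+\frac sr\Big)^{(d-1)/2}g(r+s)\,ds .
\end{equation}

\medskip
\noindent{\bf Step 2:} \ {\sl Proof of \eqref{eq:key}.} \ Fix $r\geq d/2$ and write $\eps=\eps(r)$. We have $(d-1)/2=r(1-\eps/2)$ and $r\geq1/\eps$. Since $t\mapsto(1+s/t)^t$ is increasing,
\[
 (1+s/r)^{(d-1)/2}\geq(1+\eps s)^{1/\eps-1/2},
\]
with equality when $r=d/2$. Let $h(z):=z+z^2/2-\log(1+z)$, so that $z^2/2\leq h(z)\leq z^2$ for $z\geq0$. The substitution $1+\eps s=(1+z)^2$ in \eqref{eq:int} yields
\[
 u(r)\geq\frac1\eps\int_0^\infty e^{-2h(z)/\eps}\,dz\geq\frac1\eps\int_0^\infty e^{-2z^2/\eps}\,dz=\sqrt{\frac{\pi}{8\eps}} .
\]
This is the first inequality in \eqref{eq:key}. For the second, observe that
\[
 u^2\,\frac{(1-\beta)^2(1+2\beta)}\beta=\frac{2+1/\beta}{4(1+\beta)^2}\leq\frac38<\frac\pi8 .
\]
Here we used that the middle expression decreases in $\beta$ and equals $3/8$ at $\beta=1/\sqrt3$.

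\medskip
\noindent{\bf Step 3:} \ {\sl Proof of \eqref{eq:signs}.} \ From $S/P=2-3\beta+1/\beta$ and $1/u=2-2\beta^2$ we get
\[
 u'+\frac Pu=P\left(\eps-\frac{(1-\beta)^2(1+2\beta)}\beta\right)>0 .
\]
Hence
\begin{equation}\label{eq:slope}
 0\geq u'>-\frac Pu=-\frac{2\beta^2}{1+3\beta^2}>-\frac12 .
\end{equation}
Regard $P$ and $S$ as functions of $u$, so that $d/du=\beta^{-1}(1-\beta^2)^2\,d/d\beta$. By \eqref{eq:PS},
\[
 P_u=\frac{2(1+3\beta^4)}{(1+3\beta^2)^2}\leq1,\qquad
 -S_u\leq\frac{(1-\beta^2)^2}{8\beta}\leq\frac{1-\beta^2}{2\beta^2} .
\]
Differentiating \eqref{eq:u}, we find
\begin{equation}\label{eq:lap}
 \Delta u=u''+(2-\eps)u'=\eps'P+\big[2-\eps(1-P_u)-S_u\big]u' .
\end{equation}
The bracket is at most $(1+3\beta^2)/(2\beta^2)$, and $\eps'P>0$. So \eqref{eq:slope} gives $\Delta u>-1$. Lastly, $u'\to0$ by \eqref{eq:beta}, and then $\Delta u\to0$ by \eqref{eq:lap}.
\end{proof}

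We turn to the matching condition. The function $\phi(r):=r^{1-d/2}J_{d/2-1}(r)$ is positive and solves $-\Delta\phi=\phi$ in $B_{j_1}$. Its logarithmic derivative $\psi:=-\phi'/\phi=J_{d/2}/J_{d/2-1}$ satisfies
\begin{equation}\label{eq:psi}
 \psi'=1+\psi^2-\frac{d-1}r\,\psi,\qquad \psi(r)=\sum_{i=1}^\infty\frac{2r}{j_i^2-r^2},
\end{equation}
and $\psi(r)\sim r/d$ as $r\to0$. The series comes from the product formula for Bessel functions \cite[Chapter XV]{Wa}.

\begin{lemma}\label{lem:R}
Equation \eqref{eq:R} has a solution, and every solution satisfies $R>d/2$.
\end{lemma}

\begin{proof}
On $(0,j_1)$ the function $\psi$ increases from $0$ to $\infty$, while the right-hand side of \eqref{eq:R} is bounded and at least $1/\sqrt3$. So a solution exists.

If $\psi$ first met the line $2r/d$ at some $r_0\in(0,d/2)$, then \eqref{eq:psi} would give $\psi'(r_0)=(2r_0/d)^2-1+2/d<2/d$, which is impossible. Hence, for $0<r\leq d/2$,
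\[
 \psi(r)\leq\frac{2r}d<\beta+\frac{2r}d(1-\beta^2).\qedhere
\]
\end{proof}

Fix any solution $R$ of \eqref{eq:R}; its uniqueness will follow in Section~\ref{sec:stab}. Define $M_d$ and $W$ by \eqref{eq:M} and \eqref{eq:W}, and put
\[
 b(r):=\begin{cases}\psi(r)-\dfrac{r}{d\,W(r)},& r\leq R,\\[1.5ex] \beta(r),& r\geq R,\end{cases}
 \qquad\quad \theta:=2(1-b^2)W-1 .
\]
Condition \eqref{eq:R} says exactly that $b$ is continuous.

\begin{proposition}\label{prop:profile}
The functions $W$, $b$ and $\theta$ have the following properties.
\begin{enumerate}
\item The distribution $1+\Delta W$ is a nonnegative measure. It vanishes in $B_R$, has a positive surface density on $\partial B_R$, and has a positive volume density in $\{|y|>R\}$ which tends to $1$ at infinity.
\item We have $0\leq b<1$, $\theta>0$ in $B_R$, and $\theta=0$ outside $B_R$.
\item For every $f\in H^1(\Rd)$,
\[
 \QQ_W(f)=\int_{\Rd}W^2\Big|\nabla f+b\,f\,\frac y{|y|}\Big|^2dy .
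\]
\end{enumerate}
In particular, $W$ is admissible.
\end{proposition}

\begin{proof}
The radial derivative of $W$ jumps at $R$ by $u'(R)+R/d$. This is positive by \eqref{eq:signs} and Lemma~\ref{lem:R}. The rest of (i) is contained in Lemma~\ref{lem:outer}.

Next we claim that, for $r\neq R$,
\begin{equation}\label{eq:riccati}
 b'+\Big(\frac{2W'}W+\frac{d-1}r\Big)b=1+b^2-\frac1W .
\end{equation}
For $r>R$ this is \eqref{eq:beta}, since there $1/W=2(1-\beta^2)$ and $W'/W=2\beta\beta'/(1-\beta^2)$. For $r<R$ we have $b=-(\log(\phi/W))'$, and \eqref{eq:riccati} is a rewriting of
\[
 \dive\big(W^2\nabla(\phi/W)\big)=W\Delta\phi-\phi\Delta W=(W-W^2)\,\phi/W .
\]
Consequently the bounded, locally Lipschitz vector field $Y:=W^2b\,y/|y|$ satisfies $\dive Y=W^2(1+b^2)-W$. Expanding the square in (iii) and integrating $Y\cdot\nabla(f^2)$ by parts proves (iii).

For (ii), it suffices to show that $b$ is nondecreasing on $[0,R]$. Indeed, $b(0)=0$, $b(R)<1$, $\theta(R)=0$, and $W$ is strictly decreasing on $[0,R]$. By \eqref{eq:riccati}, $R>d/2$ and \eqref{eq:key},
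\begin{align*}
 b'(R-)&=3\beta^2-1-(2-\eps)\beta+\frac{4R}d\,\beta(1-\beta^2)\\
 &>\eps\beta-(1-\beta)^2(1+2\beta)>0,
\end{align*}
where $\beta$ and $\eps$ are evaluated at $R$. Let $a:=\sqrt{2dM_d}>R$. On $[0,R]$ we have $r/(dW)=2r/(a^2-r^2)$, so \eqref{eq:psi} gives
\[
 b(r)=2\sum_{m=0}^\infty c_m r^{2m+1},\qquad c_m:=\sum_{i=1}^\infty j_i^{-2m-2}-a^{-2m-2}.
\]
The radius of convergence exceeds $R$. If no $c_m$ is negative, we are done. Otherwise $a<j_1$, and so $a^{2m+2}c_m$ decreases in $m$. There is then an index $m_0$ with $c_m\geq0$ for $m<m_0$ and $c_m<0$ for $m\geq m_0$. Every term of the series for $r^{-2m_0}b'(r)$ is nonincreasing in $r$. The sum is positive at $R$, hence on $(0,R]$. This proves (ii).

Finally, $W+|y|^2/(2d)$ is continuous and subharmonic by (i), and $\QQ_W\geq0$ by (iii). So $W$ is admissible.
\end{proof}

\section{Stability and nonexistence}\label{sec:stab}

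The upper bound and the description of maximizing sequences both follow from a single inequality.

\begin{proposition}\label{prop:stab}
There is a positive, continuous, integrable function $\varrho$ on $\Rd$ such that, for every admissible $w$ and every $x\in\Rd$,
\begin{equation}\label{eq:stab}
 w(x)+\int_{\Rd}\big(w(x+y)-W(y)\big)^2\varrho(y)\,dy\leq M_d .
\end{equation}
\end{proposition}

\begin{proof}
By translation we may take $x=0$. Let
\[
 F(y):=\exp\Big(-\int_0^{|y|}b(r)\,dr\Big).
\]
Since $b\geq1/\sqrt3$ outside $B_R$, this function decays exponentially and lies in $H^1(\Rd)$. We have $|\nabla F|=bF$, and $\QQ_W(F)=0$ by Proposition~\ref{prop:profile}(iii). Writing $\zeta:=w-W$, we obtain
\begin{align*}
 0\leq\QQ_w(F)&=\int_{\Rd}\big[w-(1-b^2)w^2\big]F^2\,dy\\
 &=-\int_{B_R}\theta F^2\zeta\,dy-\int_{\Rd}(1-b^2)F^2\zeta^2\,dy .
\end{align*}
For $r<R$, Definition~\ref{def:gen}(i) and \eqref{eq:W} show that the mean of $\zeta$ over $\partial B_r$ is at least $w(0)-M_d$. The weight $\theta F^2$ is radial and positive in $B_R$. Hence
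\[
 \int_{B_R}\theta F^2\zeta\,dy\geq\big(w(0)-M_d\big)\int_{B_R}\theta F^2\,dy .
\]
This proves \eqref{eq:stab} with $\varrho:=(1-b^2)F^2\big/\int_{B_R}\theta F^2\,dy$.
\end{proof}

\begin{lemma}\label{lem:adm}
If $\lambda(\Om,V)\geq1$, then $w_{\Om,V}$ is admissible, and it solves $-\Delta w+Vw=1$ in the sense of distributions in $\Om$.
\end{lemma}

\begin{proof}
Assume first that $\Om$ is bounded and smooth and that $V$ is bounded. Then $w=w_{\Om,V}$ is nonnegative and continuous on $\Rd$. The function $w+|x|^2/(2d)$ is subharmonic in $\Om$. It also has the sub-mean value property at each point outside $\Om$, because $w$ vanishes there. So it is subharmonic in $\Rd$, which gives Definition~\ref{def:gen}(i).

For $f\in C_c^\infty(\Rd)$, test the equation with $wf^2\in H_0^1(\Om)$ to get
\begin{equation}\label{eq:gsr}
 \int\big(|\nabla(wf)|^2+Vw^2f^2\big)\,dx=\int\big(w^2|\nabla f|^2+wf^2\big)\,dx .
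\end{equation}
The left-hand side is at least $\int w^2f^2\,dx$. Thus $\QQ_w(f)\geq0$, and by density this holds for all $f\in H^1(\Rd)$.

In the general case, each set of an exhaustion has $\lambda\geq1$. Its torsion function is admissible, hence bounded by $M_d$ by Proposition~\ref{prop:stab}. Both conditions of Definition~\ref{def:gen}, and the equation, pass to the limit by dominated convergence.
\end{proof}

To return from potentials to open sets we use the following special case of the density theorem for relaxed Dirichlet problems. It requires $d\geq2$.

\begin{lemma}[see \cite{DMM} and Chapter 4 of \cite{BuBu}]\label{lem:density}
Let $B\subset\Rd$ be a ball and $0\leq V\in C(\overline B)$. There are open sets $\Om_k\subset B$ with the following property. For every $f\in L^2(B)$, the solutions $v_k\in H_0^1(\Om_k)$ of $-\Delta v_k=f$, extended by zero, converge in $L^2(B)$ to the solution $v\in H_0^1(B)$ of $-\Delta v+Vv=f$.
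\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The statement about \eqref{eq:beta} is Lemma~\ref{lem:beta}.

\medskip
\noindent{\bf Step 1:} \ {\sl The radius $R$ is unique.} \ Two solutions of \eqref{eq:R} give two admissible profiles $W$ and $\widetilde W$, and Proposition~\ref{prop:stab} holds with either one as the reference profile. Applying it both ways at $x=0$, we get $W(0)=\widetilde W(0)$ and then $W=\widetilde W$. By Proposition~\ref{prop:profile}(i), the profile determines $R$.

\medskip
\noindent{\bf Step 2:} \ {\sl The strict upper bound.} \ After rescaling $\Om$ and $V$, assume that $\lambda(\Om,V)=1$. Let $w=w_{\Om,V}$. Lemma~\ref{lem:adm} and Proposition~\ref{prop:stab} give $w\leq M_d$. In particular, $C_d\leq M_d$.

Suppose that $w$ takes the value $M_d$, say at the origin. Then $w=W$ almost everywhere, by \eqref{eq:stab}. Now $\Delta w=Vw-1$ is locally bounded in $\Om$, whereas $\Delta W$ has a positive surface density on $\partial B_R$. Therefore $\Om\cap\partial B_R=\emptyset$. The comparison principle, applied along an exhaustion, gives $w(0)\leq w_{B_R}(0)=R^2/(2d)<M_d$. This contradiction proves \eqref{eq:strict}.

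\medskip
\noindent{\bf Step 3:} \ {\sl Approximation by smooth potentials.} \ Fix $\gamma>1$. Since $W$ is Lipschitz and $W\geq3/4$, convolution with a sufficiently concentrated mollifier gives a smooth function $W_\gamma$ with $\gamma^{-1}W\leq W_\gamma\leq\gamma W$. By Proposition~\ref{prop:profile}(i), the potential
\[
 V:=(1+\Delta W_\gamma)/W_\gamma
\]
is smooth and nonnegative, and it tends to $4/3$ at infinity. As $-\Delta W_\gamma+VW_\gamma=1$, identity \eqref{eq:gsr} holds for $w=W_\gamma$. Together with $\QQ_W\geq0$, it shows that
\[
 \lambda(B_L,V)\geq\lambda(\Rd,V)\geq\gamma^{-4}\qquad\text{for every }L>0 .
\]

As $L\to\infty$, the functions $w_{B_L,V}$ increase and stay below $W_\gamma$. Write their limit as $W_\gamma-v$. Then $v\geq0$ is a bounded solution of $\Delta v=Vv$ in $\Rd$. Outside a compact set $V\geq1$. Comparing $v$ with multiples of $\sum_i\cosh(y_i-x_i)$ on large cubes centered at $x$, we see that $v(x)\to0$ as $|x|\to\infty$. Being subharmonic, $v$ vanishes. We may thus fix $L$ with $\|w_{B_L,V}\|_\infty\geq\gamma^{-2}M_d$.

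\medskip
\noindent{\bf Step 4:} \ {\sl Approximation by open sets.} \ Let $\Om_k\subset B_L$ be given by Lemma~\ref{lem:density}. Denote the solution operators on $L^2(B_L)$ by $T_k$ and $T$. They are uniformly bounded, and $T_k\to T$ strongly. Taking $f=1$ gives
\[
 \liminf_{k\to\infty}\|w_{\Om_k}\|_\infty\geq\|w_{B_L,V}\|_\infty .
\]
Suppose that $\lambda(\Om_k)\to\ell<\infty$ along a subsequence. The normalized first eigenfunctions $f_k$ are then bounded in $H_0^1(B_L)$, and a further subsequence converges in $L^2$ to some $f\neq0$. From $f_k=\lambda(\Om_k)T_kf_k$ we get $f=\ell\,Tf$, so $\ell\geq\lambda(B_L,V)$. Altogether,
\[
 C_d\geq\liminf_{k\to\infty}\GG(\Om_k)\geq\gamma^{-6}M_d .
\]
Letting $\gamma\to1$ gives $C_d=M_d$.

Lastly, given an open set $\Om$ and $x\in\Om$, exhaust $\Om$ by bounded smooth sets and keep the component containing $x$. These components have $\lambda\geq\lambda(\Om)$, and their torsion functions at $x$ increase to $w_\Om(x)$. So bounded, connected, smooth sets give the same supremum.
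\end{proof}

Corollary~\ref{cor:gen} now follows from Propositions~\ref{prop:profile} and \ref{prop:stab}, since $W(0)=M_d=C_d$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Translate so that $x_k=0$. By Lemma~\ref{lem:adm} and \eqref{eq:stab},
\[
 \int_{\Rd}(w_{\Om_k}-W)^2\varrho\,dy\leq M_d-w_{\Om_k}(0)\longrightarrow0 .
\]
As $\varrho$ is positive and continuous, this proves (i). It also proves (ii), because $w_{\Om_k}=0$ outside $\Om_k$ while $W\geq3/4$.

Let $B$ be an open ball which meets $\{|y|\geq R\}$. By (ii), $B$ meets $\Om_k$ for large $k$. If $B\subset\Om_k$ along a subsequence, then (i) gives $\Delta W=-1$ in $B$, contrary to Proposition~\ref{prop:profile}(i). So for large $k$ the ball $B$ meets both $\Om_k$ and its complement, which proves (iii).

Finally, suppose that $\GG(\Om)=C_d$, and normalize $\lambda(\Om)=1$. Apply (ii) to the constant sequence $\Om_k=\Om$, with points $x_k$ such that $w_\Om(x_k)\to M_d$. It gives $|\Om|\geq|B_L|$ for every $L$, so $\Om$ has infinite measure.
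\end{proof}

\section{The limit $d\to\infty$}\label{sec:limit}

In high dimension the sharp constant is controlled by the value of $u$ at $r=d/2$, which we can read off from \eqref{eq:int}.

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
By \eqref{eq:M},
\begin{equation}\label{eq:split}
 M_d=\frac d8+u(d/2)+\int_{d/2}^R\Big(\frac rd+u'(r)\Big)dr .
\end{equation}
We have $R>d/2$, and by \eqref{eq:slope} the integrand lies in $(0,R/d]$. Since $\eps(d/2)=2/d$, the first inequality in \eqref{eq:key} gives $u(d/2)\geq\sqrt{\pi d}/4$. This proves the lower bound.

The first zero of $J_\nu$ is $\nu+O(\nu^{1/3})$ as $\nu\to\infty$ \cite[Chapter XV]{Wa}. As $R<j_1$, the integral in \eqref{eq:split} is $O(d^{1/3})$. At $r=d/2$, the substitution used in Step~2 of Lemma~\ref{lem:outer} turns \eqref{eq:int} into
\[
 u(d/2)=d\int_0^\infty e^{-d\,h(z)}\,g\Big(\frac d2(1+z)^2\Big)\,dz .
\]
The second inequality in \eqref{eq:key} implies $1-\beta\leq\sqrt{\eps/3}$. So \eqref{eq:g} gives $0\leq g-\frac12\leq\sqrt\eps$. At $r=\frac d2(1+z)^2$ we have $\eps\leq2/d+4z$. Since $h(z)\geq z^2/2$, replacing $g$ by $1/2$ causes an error of at most
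\[
 d\int_0^\infty e^{-dz^2/2}\sqrt{2/d+4z}\,dz=O(d^{1/4}).
\]
Finally, $h(z)=z^2+O(z^3)$ near zero, so Laplace's method gives
\[
 \frac d2\int_0^\infty e^{-d\,h(z)}\,dz=\frac{\sqrt{\pi d}}4+O(1).
\]
Inserting these estimates into \eqref{eq:split} completes the proof.
\end{proof}

\end{document}
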